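\documentclass[a4paper,11pt]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{parg}[thm]{}

\newcommand{\ph}{\varphi}
\newcommand{\w}{\widetilde}
\newcommand{\ma}{\mathcal}
\newcommand{\la}{\longrightarrow}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\lead}{\operatorname{in}}

\title[The anticanonical degree of Fano manifolds]{The anticanonical degree of Fano manifolds with semistable tangent bundle, or with Picard number one and dimension at most eight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent Let $X$ be a smooth complex Fano variety of dimension $n$. Its degree is the positive integer $(-K_X)^n$, which for $X=\pr^n$ equals $(n+1)^n$. From dimension $4$ on, larger values occur: for instance $\pr_{\pr^3}(\ma{O}\oplus\ma{O}(3))$ has degree $800$ (see \cite[Ch.~5]{debarre}). A long-standing conjecture predicts that $(-K_X)^n\leq(n+1)^n$ when the Picard number $\rho_X$ is one. For $n\leq 3$ this follows from the classification. For $n=4$ it was proved by Hwang \cite{hwang03}, in response to a conjecture of Miyaoka on the dimension of the anticanonical system.

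Here we prove the conjectured bound in every dimension, and for every Picard number, when the tangent bundle is semistable. We also prove the conjecture itself up to dimension $8$.

\begin{thm*}
Let $X$ be a smooth complex Fano variety of dimension $n$.
\begin{enumerate}
\item[(a)] If $T_X$ is slope semistable with respect to some ample divisor, then
$$(-K_X)^n\leq(n+1)^n\quad\text{and}\quad
h^0(X,-kK_X)\leq\binom{(n+1)k+n}{n}\ \text{ for all }k\geq 1.$$
\item[(b)] If $\rho_X=1$ and $n\leq 8$, then $(-K_X)^n\leq(n+1)^n$.
\end{enumerate}
Each of these inequalities is an equality if and only if $X\cong\pr^n$.
\end{thm*}

\noindent Part (a) does not imply the whole conjecture, because Kanemitsu \cite{kanemitsu} has found Fano manifolds with $\rho_X=1$ and unstable tangent bundle. We do not settle the unstable case for $n\geq 9$, see \S\ref{open}.

For $\rho_X=1$ and arbitrary $n$, the work of Nadel, Campana, and Koll\'ar, Miyaoka and Mori \cite{nadel,campana,KMM} gives the bound $(n(n+1))^n$. The work closest to ours is that of Ran and Clemens \cite{ran,RC}, who study the positivity of sheaves of differential operators. They obtain bounds in terms of the index, and the bound $(2n)^n$ when $T_X$ is semistable. The sharp bound $(n+1)^n$ was proved by Fujita \cite{fujita} for K-semistable Fano manifolds, after results of Berman and Berndtsson \cite{BB}. K-semistability is a strictly stronger hypothesis than the one in (a), see \S\ref{KE}.

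Our argument has two parts. First, we filter the sections of $-kK_X$ by their order of vanishing at a point moving on a curve, and take determinants, as in the classical Pl\"ucker formula. This bounds a weighted \emph{average} of the vanishing orders in terms of the slopes of $T_X$. The passage from an average vanishing order to a bound on the degree is the one used in \cite{fujita}. Second, rational curves through the point force the initial forms of sections to vanish along their tangent directions. For $n\leq 8$, this makes up for the possible instability of $T_X$. The use of minimal rational curves to control degrees and destabilizing subsheaves goes back to Hwang \cite{hwang98,hwang03}.

\section{Preliminaries}

\subsection{Notations}
The ground field is $\C$, and we assume $n\geq 2$, the case $n=1$ being trivial. If $V$ is a vector space, $\pr(V)$ is the space of lines in $V$. For $y,w\in\R^n$ we set $|y|:=\sum_iy_i$ and $\langle w,y\rangle:=\sum_iw_iy_i$. For $t\in\R$ we set $t_+:=\max(t,0)$. Semistable always means slope semistable.

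\subsection{Semistable bundles}\label{ss}
We use two standard results. On a smooth projective curve, a tensor product of semistable bundles is semistable \cite[Th.~3.1.4]{HL}. Moreover, if $H$ is an ample divisor on $X$, an $H$-semistable torsion-free sheaf restricts to a semistable bundle on a general complete intersection curve cut by suitable large multiples of $H$ (the Mehta--Ramanathan theorem, \cite[Th.~7.2.1]{HL}). Hence the Harder--Narasimhan filtration of $T_X$ restricts, on such a curve $B$, to that of $T_{X|B}$.

Let $B\subset X$ be a smooth projective curve, and $x\in B$. A basis of $T_xX$ is \emph{adapted} if the fiber at $x$ of each term of the Harder--Narasimhan filtration of $T_{X|B}$ is spanned by some of its vectors. Each basis vector then belongs to one graded piece of the filtration. We denote by $\mu_i$ the slope of the piece corresponding to the $i$th vector.

\subsection{Initial forms}\label{initial}
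Let $L$ be a line bundle on $X$ and $x\in X$. Fix a generator of the fiber of $L$ at $x$, and a basis of $T_xX$ with dual coordinates $z_1,\dotsc,z_n$. A section of $L$ with multiplicity $m$ at $x$ has an initial form, which is a homogeneous polynomial of degree $m$. These forms, together with zero, make up a vector space $W_m$, and
$$W:=\bigoplus_{m\geq 0}W_m\subset\C[z_1,\dotsc,z_n]$$
has dimension $h^0(X,L)$.

We call $A\subset\N^n$ a \emph{set of exponents} for $L$ at $x$ if the map $W\to\C^A$, given by the coefficients of the monomials $z^\alpha$ with $\alpha\in A$, is an isomorphism. For any monomial order, the exponents of the leading monomials of the non-zero elements of $W$ form such a set.

\subsection{Minimal rational curves}\label{mrc}
Fix an irreducible dominating family of rational curves on the Fano manifold $X$, of minimal anticanonical degree $d$, and set $p:=d-2$. A general member $\ell$ avoids any given closed subset of codimension at least $2$, and its normalization $g\colon\pr^1\to X$ is an immersion with
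\begin{equation}\label{standard}
g^*T_X\cong\ma{O}(2)\oplus\ma{O}(1)^{\oplus p}\oplus\ma{O}^{\oplus(n-1-p)},
\end{equation}
where $\ma{O}(2)=T_{\pr^1}$ \cite[II.3.7 and IV.2.9]{kollar}.

For $x$ in a dense open subset $X_0\subset X$, let $\ma{C}_x\subset\pr(T_xX)$ be the variety of minimal rational tangents, namely the closure of the set of tangent directions at $x$ of the curves of the family. It has pure dimension $p$. A general point of any of its components is the tangent direction of a general member $\ell$, smooth at $x$. The affine tangent space of $\ma{C}_x$ at this point is the fiber at $x$ of the subbundle $\ma{O}(2)\oplus\ma{O}(1)^{\oplus p}$ \cite[Prop.~1.4 and 2.3]{hwang01}. Since the family is irreducible, all components of $\ma{C}_x$ have the same degree. We shrink $X_0$ whenever necessary.

We will need the following results.
\begin{enumerate}
\item[(i)] If $X\not\cong\pr^n$, then $d\leq n$ \cite[Cor.~0.4]{CMS}.
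\item[(ii)] If $\rho_X=1$ and $T_X$ has a non-zero subsheaf whose pull-back by the general $g$ is an ample vector bundle, then $X\cong\pr^n$ \cite[Prop.~2.7]{ADK}.
\item[(iii)] If $\ma{C}_x$ is a union of linear subspaces for general $x$, then its irreducible components are pairwise disjoint \cite[Prop.~2.2]{hwang07}.
\end{enumerate}

\subsection{A measure on the orthant}\label{measure}
Let $\nu$ be the probability measure $(n+1)!\,(1-|y|)_+\,dy$ on $\R^n_{\geq 0}$. For positive numbers $a_1,\dotsc,a_m$, with $m\leq n$, set
$$\ph(a_1,\dotsc,a_m):=\nu\Bigl\{\frac{y_1}{a_1}+\cdots+\frac{y_m}{a_m}>1\Bigr\}.$$
This function is continuous. When the $a_j$ are distinct, we have
\begin{equation}\label{phi}
\ph(a_1,\dotsc,a_m)=\sum_{j=1}^mc_j(1-a_j)_+^{n+1},
\qquad c_j:=\prod_{l\neq j}\frac{a_l}{a_l-a_j}.
\end{equation}
Indeed, let $D$ be the region in the definition of $\ph$. The formula for the tail of a sum of independent exponential variables gives $\int_De^{-\lambda|y|}dy=\lambda^{-n}\sum_jc_je^{-\lambda a_j}$ for $\lambda>0$. Therefore the two functions
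$$s\mapsto\int_D(s-|y|)_+\,dy\qquad\text{and}\qquad
s\mapsto\frac{1}{(n+1)!}\sum_jc_j(s-a_j)_+^{n+1}$$
have the same Laplace transform, and \eqref{phi} follows by taking $s=1$.

Equivalently, $\ph(a_1,\dotsc,a_m)$ is $(-1)^{m-1}a_1\cdots a_m$ times the divided difference of $(1-t)_+^{n+1}/t$ at $a_1,\dotsc,a_m$. In this form the formula also holds when some $a_j$ coincide.

Finally, the map $(y_1,y_2)\mapsto(2\min(y_1,y_2),|y_1-y_2|)$ preserves both $y_1+y_2$ and the Lebesgue measure on the quadrant. Thus, if $\Lambda:=y_3/b_1+\cdots+y_{m+2}/b_m$ with $m+2\leq n$, inclusion-exclusion gives
\begin{multline}\label{two}
\nu\Bigl\{\frac{y_1}{a}+\Lambda\leq 1,\ \frac{y_2}{a}+\Lambda\leq 1\Bigr\}\\
=1-2\ph(a,b_1,\dotsc,b_m)+\ph(2a,b_1,\dotsc,b_m).
\end{multline}

\section{Proof of the Theorem}

\begin{parg}\label{pluecker}
Let $B\subset X$ be a smooth projective curve and $L$ a line bundle on $X$. We claim that for all but finitely many $x\in B$, for every adapted basis of $T_xX$, and for every set of exponents $A$ for $L$ at $x$, we have
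\begin{equation}\label{key}
\sum_{\alpha\in A}\langle\mu,\alpha\rangle\leq h^0(X,L)\,(L\cdot B).
\end{equation}

Set $\ma{K}_0:=H^0(X,L)\otimes\ma{O}_B$. For $m\geq 1$, let $\ma{K}_m$ be the kernel of the Taylor map
$$\ma{K}_0\la J^{m-1}(L)_{|B},$$
where $J^{m-1}(L)$ is the bundle of jets of order $m-1$ of $L$ on $X$. The $\ma{K}_m$ form a decreasing sequence of subbundles, and $\ma{K}_m=0$ for $m\gg 0$. The Taylor maps induce injections
$$\ma{W}_m:=\ma{K}_m/\ma{K}_{m+1}\la(\Sym^m\Omega_X\otimes L)_{|B}.$$
As $\ma{K}_0$ is trivial, we have $\sum_m\deg\ma{W}_m=0$.

Choose $x\in B$ where all the Taylor maps have their generic rank; this excludes finitely many points. Then the fiber of $\ma{W}_m$ at $x$ is the space $W_m$ of \S\ref{initial}. Its dimension $N_m$ is the cardinality of $A_m:=\{\alpha\in A\,|\,|\alpha|=m\}$.

Fix $m$ with $N_m>0$, and set $\ma{E}:=\bigwedge^{N_m}\Sym^m\Omega_{X|B}$. In a local adapted frame, give the coordinate $z_i$ the weight $\mu_i$. For every $c\in\R$, the $z_i$ of weight at most $c$ span a term of the Harder--Narasimhan filtration of $\Omega_{X|B}$. Hence the wedges of monomials of total weight at most $c$ span a well-defined subbundle $\ma{E}_{\leq c}\subset\ma{E}$. The quotient $\ma{E}_{\leq c}/\ma{E}_{<c}$ is a direct summand of a sum of tensor products of graded pieces of $\Omega_{X|B}$, each product having slope $-c$. By \S\ref{ss}, this quotient is zero or semistable of slope $-c$.

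Let $c$ be minimal such that $\det\ma{W}_m$ maps into $\ma{E}_{\leq c}\otimes L^{\otimes N_m}$. The induced map to $(\ma{E}_{\leq c}/\ma{E}_{<c})\otimes L^{\otimes N_m}$ is non-zero, so
$$\deg\ma{W}_m\leq N_m(L\cdot B)-c.$$
On the other hand, the Pl\"ucker coordinate of $W_m$ indexed by $A_m$ is non-zero, so $\sum_{\alpha\in A_m}\langle\mu,\alpha\rangle\leq c$. Adding over $m$, we get \eqref{key}.
\end{parg}

\begin{parg}\label{volume}
Assume that all the $\mu_i$ are positive, and set
$$w_i:=\frac{n\mu_i}{-K_X\cdot B},\qquad R:=\frac{1}{w_1\cdots w_n}.$$
For $L=-kK_X$, inequality \eqref{key} can be written as
\begin{equation}\label{hinge}
k\,h^0(X,-kK_X)\leq\sum_{\alpha\in A}\bigl((n+1)k-\langle w,\alpha\rangle\bigr).
\end{equation}
We call \emph{normalized exponents} the points $y$ with $y_i=w_i\alpha_i/((n+1)k)$, for $\alpha\in A$. They lie in a lattice of covolume $R^{-1}((n+1)k)^{-n}$, and \eqref{hinge} gives $h^0(X,-kK_X)\leq(n+1)\sum_y(1-|y|)_+$.

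Let $\Pi\subset\R^n_{\geq 0}$ be a polyhedron. Suppose that for infinitely many $k$ we can choose $x$, the basis and $A$ as in \ref{pluecker}, so that all the normalized exponents lie in $\Pi$. We bound the last sum by a Riemann sum over $\Pi$, divide by $k^n/n!$, and let $k\to\infty$. This yields
\begin{equation}\label{bound}
(-K_X)^n\leq(n+1)^n\,R\,\nu(\Pi).
\end{equation}
\end{parg}

\begin{parg}\label{mult}
Let $x\in X_0$ and $L=-kK_X$. We show that \emph{every $P\in W_m$ has multiplicity at least $m-dk$ at every point of $\ma{C}_x$.}

It suffices to treat a general point of a component of $\ma{C}_x$. This is the tangent direction of a curve $g\colon\pr^1\to X$ as in \eqref{standard}, with $g^{-1}(x)=\{0\}$. Let $\sigma\colon\w{X}\to X$ be the blow-up of $x$, with exceptional divisor $E$, and let $\w{g}$ be the lifting of $g$. The inclusion $\sigma^*T_X(-E)\subset T_{\w{X}}$ and \eqref{standard} show that every summand of $\w{g}^*T_{\w{X}}$ has degree at least $-1$.

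A section with initial form $P$ gives a section $\w{s}$ of $M:=\sigma^*L(-mE)$, whose restriction to $E$ is $P$. Let $j$ be the multiplicity of $\w{s}$ at a general point of $\w{g}(\pr^1)$. The $j$th jet of $\w{s}$ is a non-zero section of $\w{g}^*(\Sym^j\Omega_{\w{X}}\otimes M)$, and the summands of this bundle have degree at most $j+dk-m$. Thus $j\geq m-dk$. By semicontinuity $\w{s}$ has multiplicity at least $j$ at $\w{g}(0)$, and so does $P$.
\end{parg}

\begin{parg}\label{parta}
We prove (a). Let $B$ be a general complete intersection curve such that $T_{X|B}$ is semistable. Then $B$ meets $X_0$, every basis is adapted, and $w_i=1$ for all $i$. Set $e:=(n+1)k$. By \eqref{hinge},
$$k\,h^0(X,-kK_X)\leq\sum_{\alpha\in A}(e-|\alpha|)\leq\sum_{|\alpha|\leq e}(e-|\alpha|)=k\binom{e+n}{n}.$$
For the last equality, observe that among the monomials of degree $e$ in $n+1$ variables, each variable has average exponent $k$. This is the bound on $h^0$, and the bound on the degree is \eqref{bound} with $\Pi=\R^n_{\geq 0}$. Both are equalities for $\pr^n$.

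Suppose that $X\not\cong\pr^n$, so that $d\leq n$ by \S\ref{mrc}(i). Take $x\in B\cap X_0$, and a basis whose first vector gives a point of $\ma{C}_x$. By \ref{mult}, every monomial $z^\alpha$ occurring in an element of $W$ has $\alpha_1\leq nk$.

If the bound on $h^0$ were an equality, then $A$ would be contained in $\{|\alpha|\leq e\}$, and would coincide with this set by cardinality. This is impossible, because $(e,0,\dotsc,0)\not\in A$. Similarly, \eqref{bound} applies with $\Pi=\{y_1\leq n/(n+1)\}$, and $\nu(\Pi)<1$. Hence both inequalities are strict, and (a) is proved.
\end{parg}

\begin{parg}\label{HN}
We turn to (b). By (a), we can assume that $\rho_X=1$ and that $T_X$ is not semistable; in particular $X\not\cong\pr^n$. We have to show that $(-K_X)^n<(n+1)^n$. Let
$$0=F_0\subset F_1\subset\cdots\subset F_s=T_X,\qquad s\geq 2,$$
be the Harder--Narasimhan filtration, and set $F:=F_{s-1}$ and $Q:=T_X/F$. The $F_j$ are subbundles outside a closed subset of codimension at least $2$, which the general curve $\ell$ avoids. Let $r_j$ be the rank of $F_j/F_{j-1}$, and $d_j$ its degree on $\ell$. Since $\rho_X=1$, slopes can be computed on $\ell$, so the numbers $d_j/r_j$ are strictly decreasing. Arguing as in \cite{hwang98}, we check that
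\begin{equation}\label{constraints}
d_s\geq 2\qquad\text{and}\qquad d_1<r_1.
\end{equation}

As $X$ is rationally connected, $Q$ is ample on a general very free rational curve, so $d_s>0$. The Lie bracket induces an $\ma{O}_X$-linear map $\bigwedge^2F\to Q$. This map vanishes by \S\ref{ss}, because $2d_{s-1}/r_{s-1}>d_s/r_s$. Thus $F$ is a foliation, and $Q$ carries the Bott connection along $F$. If $\ell$ were tangent to $F$, then $g^*Q$ would have a holomorphic connection, contradicting $d_s>0$.

Therefore the map $T_{\pr^1}\to g^*Q$ is non-zero. Since $g^*Q$ is globally generated, we get $d_s\geq 2$. We also see that no component of $\ma{C}_x$ is contained in $\pr(F_x)$.

Moreover $g^*F_1$ injects into $g^*T_X/T_{\pr^1}$, so its summands have degree at most $1$. They cannot all have degree $1$, by \S\ref{mrc}(ii). This proves \eqref{constraints}.

It follows that $r_j\geq d_j+1\geq 2$ for every $j$, and that $(r_{s-1}-1)/r_{s-1}>2/r_s$. The last inequality forces $r_{s-1}+r_s\geq 7$. For $n\leq 8$ we conclude that $s=2$, and that the possibilities for $(r_1,d_1)$ and $(r_2,d_2)$ are the eight listed in Table~\ref{table}.

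Let $B$ be a general complete intersection curve as in \S\ref{ss}. The weights of \ref{volume} are $nd_j/(dr_j)$, repeated $r_j$ times, so that
$$R=\Bigl(\frac{dr_1}{nd_1}\Bigr)^{r_1}\Bigl(\frac{dr_2}{nd_2}\Bigr)^{r_2},\qquad d=d_1+d_2.$$
Set
$$a:=\frac{n}{n+1}\cdot\frac{d_2}{r_2}\quad<\quad b:=\frac{n}{n+1}\cdot\frac{d_1}{r_1}.$$
In terms of normalized exponents, $\alpha_i/(dk)$ equals $y_i/b$ if the $i$th basis vector lies in $F_x$, and $y_i/a$ otherwise.
\end{parg}

\begin{table}[ht]
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{c|c|c|c|c|c|c|c}
case & $n$ & $(r_1,d_1)$ & $(r_2,d_2)$ & $a$ & $b$ & $R<$ & $\nu(\Pi)<$\\
\hline
1 & 7 & $(2,1)$ & $(5,2)$ & $7/20$  & $7/16$  & $1.04$ & $0.89$\\
2 & 7 & $(3,2)$ & $(4,2)$ & $7/16$  & $7/12$  & $1.08$ & $0.89$\\
3 & 7 & $(4,3)$ & $(3,2)$ & $7/12$  & $21/32$ & $1.02$ & $0.89$\\
4 & 8 & $(3,2)$ & $(5,3)$ & $8/15$  & $16/27$ & $1.02$ & $0.89$\\
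5 & 8 & $(5,4)$ & $(3,2)$ & $16/27$ & $32/45$ & $1.04$ & $0.89$\\
\hline
6 & 8 & $(2,1)$ & $(6,2)$ & $8/27$  & $4/9$   & $1.15$ & $0.79$\\
7 & 8 & $(4,3)$ & $(4,2)$ & $4/9$   & $2/3$   & $1.18$ & $0.80$\\
8 & 8 & $(3,2)$ & $(5,2)$ & $16/45$ & $16/27$ & $1.29$ & $0.72$
\end{tabular}
\medskip
\caption{The unstable types for $n\leq 8$. The last column is obtained in \ref{one} and \ref{last}.}\label{table}
\end{table}

\begin{parg}\label{one}
Let us treat cases 1 to 5. Fix $k$, a point $x\in B\cap X_0$ as in \ref{pluecker}, and a component of $\ma{C}_x$, with homogeneous prime ideal $I$. This component is not contained in $\pr(F_x)$. So we can number an adapted basis in such a way that $z_n$ vanishes on $F_x$, and $z_n\not\in I$. We use the graded reverse lexicographic order with $z_n$ as last variable, and the corresponding set of exponents $A$.

If $z_n$ divides the leading monomial of a form $G\in I$, then it divides $G$, and $G/z_n\in I$. Hence the initial ideal $\lead(I)$ is generated by monomials not involving $z_n$. The ring $\C[z]/\lead(I)$ has dimension $p+1$. Thus $p+1$ is the largest cardinality of a set $S$ of indices such that $\lead(I)$ contains no monomial in the variables $z_i$, $i\in S$. Choose such an $S$ with $p+1$ elements. By maximality, $n\in S$.

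Let $P\in W_m$ have leading monomial $z^\alpha$, and let $\beta$ be obtained from $\alpha$ by setting to zero the entries indexed by $S$. The derivative $\partial^\beta P$ has leading monomial $z^{\alpha-\beta}$, so it does not belong to $I$. By \ref{mult} we get $|\beta|\geq m-dk$, that is,
$$\sum_{i\in S}\alpha_i\leq dk.$$

The same $S$ occurs for infinitely many $k$. Since $n\in S$ and $a<b$, we can apply \eqref{bound} with
$$\Pi=\Bigl\{\frac{y_n}{a}+\sum_{i\in S\smallsetminus\{n\}}\frac{y_i}{b}\leq 1\Bigr\},
\qquad\nu(\Pi)=1-\ph(a,\underbrace{b,\dotsc,b}_{p}).$$
By \S\ref{measure}, the values of $\ph$ in the five cases, rounded to three decimal places, are
$$0.119,\quad 0.116,\quad 0.123,\quad 0.128,\quad 0.121.$$
Thus $R\,\nu(\Pi)<1.08\cdot 0.89<1$, as required.
\end{parg}

\begin{parg}\label{components}
In cases 6 to 8 we use two components of $\ma{C}_x$ at once. Set $r:=r_1$ and $q:=r_2$. Here $d_2=2$ and $p=r-1$.

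By \ref{HN} we have $g^*Q\cong\ma{O}(2)\oplus\ma{O}^{\oplus(q-1)}$, where $\ma{O}(2)$ is the image of $T_{\pr^1}$. The subbundle $\ma{O}(2)\oplus\ma{O}(1)^{\oplus p}$ of $g^*T_X$ must map into this same summand. By \S\ref{mrc}, the projection $\ma{C}_x\dashrightarrow\pr(Q_x)$ then has zero differential at general points, so it contracts every component to a point.

For general $x$ there are at least two such points. Otherwise they would define a saturated subsheaf $Q'\subset Q$ of rank one, with a non-zero map $T_{\pr^1}\to g^*Q'$. Then $Q'$ would have degree at least $2$ on $\ell$, against the semistability of $Q$.

We thus find $e_1,e_2\in T_xX$, independent modulo $F_x$, and components $\ma{C}^1,\ma{C}^2$ of $\ma{C}_x$, such that $\ma{C}^i$ is a hypersurface in $\pr(F_x\oplus\C e_i)\cong\pr^r$, different from $\pr(F_x)$. Let $\delta$ be their common degree.

In case 8 we have $\delta\geq 2$. Indeed, if $\delta=1$, then $\ma{C}^1$ and $\ma{C}^2$ both cut a line on the plane $\pr(F_x)$. So they intersect, which contradicts \S\ref{mrc}(iii).
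\end{parg}

\begin{parg}\label{last}
Choose a basis $f_1,\dotsc,f_r$ of $F_x$ with $[f_r]\not\in\ma{C}^1\cup\ma{C}^2$, and complete it by $e_1,e_2,\dotsc,e_q$ to an adapted basis of $T_xX$. Let $u_1,\dotsc,u_r,v_1,\dotsc,v_q$ be the dual coordinates. We use a lexicographic order with $u_r$ as first variable, and the corresponding set of exponents. The equation $G_i\in\C[u_1,\dotsc,u_r,v_i]$ of $\ma{C}^i$ has leading monomial $u_r^\delta$.

Fix $i\in\{1,2\}$, and let $v'$ denote the variables $v_j$ with $j\neq i$. Write a non-zero $P\in W_m$ as
$$P=\sum_\gamma(v')^\gamma P_\gamma(u_1,\dotsc,u_r,v_i).$$
By \ref{mult}, $P_\gamma$ is divisible by $G_i^{m-dk-|\gamma|}$ whenever this exponent is positive. The leading monomial $u^\alpha v^\beta$ of $P$ is the leading monomial of one of the summands. Therefore $\alpha_r/\delta+|\beta|-\beta_i\geq m-dk$. As $m=|\alpha|+|\beta|$, we obtain
$$\beta_i+\alpha_1+\cdots+\alpha_{r-1}+\Bigl(1-\frac{1}{\delta}\Bigr)\alpha_r\leq dk\qquad\text{for }i=1,2.$$

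In cases 6 and 7 we discard the term in $\alpha_r$. In case 8 we replace its coefficient by $1/2$. The normalized exponents then lie in a polyhedron $\Pi$ of the form considered in \eqref{two}. Its data $\mathbf{b}=(b_1,\dotsc,b_m)$ and the values of $\ph$, rounded to four decimal places, are as follows:
$$\renewcommand{\arraystretch}{1.2}
\begin{array}{c|c|c|c}
\text{case} & \mathbf{b} & \ph(a,\mathbf{b}) & \ph(2a,\mathbf{b})\\
\hline
6 & (b)      & 0.1169 & 0.0192\\
7 & (b,b,b)  & 0.1128 & 0.0234\\
8 & (b,b,2b) & 0.1567 & 0.0309
\end{array}$$
Formula \eqref{two} gives the bounds on $\nu(\Pi)$ recorded in Table~\ref{table}, and in each case $R\,\nu(\Pi)<0.95$. By \eqref{bound} we have $(-K_X)^n<(n+1)^n$, and the Theorem is proved.
\qed
\end{parg}

\begin{remark}
Suppose that $\rho_X=1$. Paragraph \ref{HN} recovers two known cases in which $T_X$ is semistable. One is $n\leq 6$ \cite{hwang98}. The other is index one \cite{reid}, since every graded piece of $T_X$ has positive first Chern class. In both cases (a) applies, and bounds all the numbers $h^0(X,-kK_X)$ by those of $\pr^n$. For the degree in index one, compare \cite{ran,RC}.
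\end{remark}

\section{Final remarks}

\subsection{Other polarizations, and singular varieties}
Paragraphs \ref{pluecker} and \ref{volume} only require smoothness along $B$, and they apply to any ample line bundle in place of $-K_X$. Let $X$ be a projective variety of dimension $n$, let $L$ be ample, and let $B$ be a smooth projective curve in the smooth locus of $X$. If the slopes $\mu_1,\dotsc,\mu_n$ of $T_{X|B}$ are positive, we get
$$L^n\leq\Bigl(1+\frac1n\Bigr)^n\,\frac{(L\cdot B)^n}{\mu_1\cdots\mu_n}.$$
The restriction theorem of \S\ref{ss} also holds on normal varieties \cite[Th.~7.1.1]{HL}. Hence $(-K_X)^n\leq(n+1)^n$ for every normal projective variety whose anticanonical divisor is $\mathbb{Q}$-Cartier and ample, and whose tangent sheaf is semistable with respect to some ample divisor.

\subsection{Relation with K-stability}\label{KE}
A K-semistable Fano manifold has semistable tangent bundle with respect to $-K_X$; see \cite{li}, and \cite{algebraic} for an algebraic proof. So (a) contains Fujita's bound for manifolds. The converse implication fails: the del Pezzo manifolds of degree $5$ and dimension $4$ or $5$ are K-unstable \cite{fujitaex}, while they have Picard number one and hence semistable tangent bundle.

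\subsection{Dimension at least $9$}\label{open}
Inequality \eqref{bound} and the constraints \eqref{constraints} hold in every dimension. However, the factor $R$ allowed by \eqref{constraints} grows with $n$. Already for $n=9$, the type $(r_1,d_1)=(3,2)$, $(r_2,d_2)=(6,2)$ has $R>1.66$. We do not know whether this type occurs. By the Theorem, a counterexample to the conjecture would have dimension at least $9$ and unstable tangent bundle.

\end{document}
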